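# The Matrix–Vector Complexity of Spectral Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many adaptive matrix–vector products are needed to estimate (i) tr f(A), for every continuous f, every dimension and every accuracy; (ii) Schatten norms; and (iii) the spectral density, for every singular value decay profile. In particular, the nuclear norm has complexity $\tilde\Theta(\sqrt{n/\varepsilon})$, and for the log-determinant the cost is necessarily the product of the polynomial degree and the number of Hutchinson samples. The lower bounds come from a polynomial method for matrix–vector algorithms. It rests on an exact formula for the likelihood of an adaptive transcript when one eigenvalue is planted in a Haar unitary matrix.

## 1. Introduction

An algorithm accesses a real symmetric $n\times n$ matrix $A$ through exact queries $v\mapsto Av$. It may be randomized and adaptive, and must succeed with probability $2/3$ on every input. Trivially, $n$ queries suffice. Tildes hide powers of $\log n$, and $\sigma_1\ge\dots\ge\sigma_n$ are the singular values of $A$.

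### What was known

**Spectral density.** The task is to approximate the eigenvalue distribution in Wasserstein distance $W_1$. Error $\varepsilon\|A\|$ costs $\tilde O(1/\varepsilon)$ queries [4, 5, 13]. Bhattacharjee, Jayaram, Musco, Musco and Ray [1] used deflation to get error about $\varepsilon\sigma_{l+1}$ with $O(l\log n)$ extra queries. Their $\Omega(l+1/\varepsilon)$ lower bound uses dimension $n=\Theta(l+1/\varepsilon)$. Musco, Musco, Shah, Urschel and West [14] proved $\Omega(1/\varepsilon)$ for $\varepsilon=\Omega(n^{-1/6})$, leaving open the window $1/n\ll\varepsilon\ll n^{-1/6}$.

**Schatten norms.** The nuclear norm can be estimated to relative error $\varepsilon$ with $\tilde O(\sqrt n/\varepsilon)$ queries [1], improving the $\varepsilon$-dependence in [15]. To our knowledge, no lower bound polynomial in $n$ was known for constant $\varepsilon$.

**Spectral sums.** The standard estimators of $\operatorname{tr}f(A)$ combine polynomial approximation with Hutchinson sampling [9]. Hallman and Troester [8] gave a multilevel version. Lower bounds were known for particular functions, such as $\operatorname{tr}A$ [12, 16] and $\operatorname{tr}A^{-1}$ [6].

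The two main lower bound techniques cover opposite extremes. The Wishart method [3] uses instances whose dimension is comparable to the number $m$ of queries. The reduction to block Krylov methods [6] requires $m^2<n$ and gives the algorithm about $m^2$ products.

### New results

Let $f$ be continuous on $[-1,1]$, and let $E_d(f)$ be its error of best uniform approximation by polynomials of degree at most $d$. Let $\operatorname{err}(f,n,m)$ be the infimum of the additive errors to which $m$ queries can estimate $\operatorname{tr}f(A)$ for all $\|A\|\le1$. Define
$$\Phi(f,n,m)=nE_m(f)+\sqrt{n/m}\,\max_{0\le d<m}\sqrt{d+1}\,E_d(f).$$

**Theorem 1 (every spectral sum).** There is an absolute constant $C$ such that, with $L=\lceil(C\log n)^C\rceil$, for all $f$, $n\ge 2$ and $1\le m\le n/L$,
$$\operatorname{err}(f,n,Lm)\le C\,\Phi(f,n,m),\qquad \operatorname{err}(f,n,m)\ge C^{-1}\Phi(f,n,Lm).$$

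The upper bound is a short analysis of the multilevel method. The lower bound says that this method is nearly optimal for every $f$.

**Corollary 2 (log-determinant).** Let $4\le\kappa\le n^2$ and $0<\eta\le cn$, for a small constant $c$. Estimating $\log\det A$ to additive error $\eta$ when $I\preceq A\preceq\kappa I$ takes $\tilde\Theta(\min\{n,\sqrt\kappa\,(1+n/\eta^2)\})$ queries.

**Theorem 3 (Schatten norms).** Fix $p>0$, not an even integer. For $0<\varepsilon\le1/2$, estimating $\sum_i\sigma_i^p$ to relative error $\varepsilon$ takes
$$\tilde\Theta_p\big(\min\{n,\ (n/\varepsilon)^{1/(p+1)}+1/\varepsilon\}\big)$$
queries. For positive semidefinite inputs and non-integer $p$, the same holds with exponent $1/(2p+1)$.

For a profile $s_1\ge\dots\ge s_n\ge0$, put $\Psi(s,m)=\frac1n\sum_i\min\{s_i,\,s_m/m\}$.

**Theorem 4 (spectral density).**

(a) For $m\le n$, $O(m\log^2n)$ queries give $W_1$ error $O(\Psi(\sigma(A),m))+n^{-10}\|A\|$, with no prior knowledge of $\sigma(A)$.

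(b) Let $m'=\lceil Cm\log n\rceil\le n$, for a large constant $C$. For every profile $s$, no $m$-query algorithm achieves error below $c\,\Psi(s,m')/\log^2n$ on all matrices with $\sigma_i\le s_i$ for all $i$.

The constant profile closes the window of [14] up to logarithms. Part (a) also improves on [1]. For example, if $\sigma_i=i^{-2}$ and $m\le n^{2/3}$, the error is $O(m^{-3/2}/n)$ rather than $\sigma_m/m=m^{-3}$. We do not determine the exact logarithmic factors.

**Method.** We add to the input a random block, which we call a *mask*, and rotate the sum randomly. A mask of dimension only $\tilde O(m)$ forces the expected output to be nearly a polynomial of degree $\tilde O(m)$ in each remaining eigenvalue (§3–4). Moment-matching priors, as used in statistics [11], then give the term $nE_m(f)$ and the main lower bounds of Theorems 3 and 4. The second term of $\Phi$ needs a further argument (§5).

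## 2. Conventions

Constants $C,c>0$ may change from line to line, and $n$ is assumed large. We write $\Pi_F$ for the orthogonal projection onto $F$, and:

- $\langle B\rangle=QBQ^*$, with $Q$ an independent Haar unitary;
- $\Lambda_k(\mu)$ for a diagonal matrix with $k$ independent entries of law $\mu$;
- $X_M=(U+U^*)/2$, with $U$ Haar in $U(M)$. This is the mask.

We use the following standard facts.

**(R1)** A Hermitian matrix is a real symmetric matrix of twice the dimension, with doubled eigenvalues. After padding with zeros, lower bounds may therefore use Hermitian matrices of any dimension at most $n/2$. Queries may be assumed orthonormal.

**(R2)** Knowing $B'$, one can simulate a query to $\langle B\oplus B'\rangle$ with one query to $\langle B\rangle$, by sampling $Q$ and using $Q(\langle B\rangle\oplus B')Q^*$.

**(R3)** The median of $O(\log n)$ runs has failure probability $n^{-C}$.

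**(D)** Let $g_1,g_2$ be continuous on a compact interval. By the minimax theorem, there are probability measures $\mu,\nu$ on it, with equal moments up to degree $d$, such that
$$\int g_1\,d\mu-\int g_2\,d\nu=2\inf_{\deg P\le d}\max\{\max(g_1-P),\ \max(P-g_2)\}.$$
For $g_1=g_2=f$ this equals $2E_d(f)$.

**(G)** If $\deg P\le d$ and $|P|\le1$ on $[-1,1]$, then $|P(z)|\le(|z|+\sqrt{1+|z|^2})^d\le e^{d|z|}$ for all $z\in\mathbb C$.

**(H)** The average of $g^{\mathsf T}Bg$ over $b$ standard Gaussian vectors has mean $\operatorname{tr}B$ and variance $2\|B\|_F^2/b$.

## 3. One planted eigenvalue

Consider an algorithm making $t\le N/4$ queries, each to an $N\times N$ unitary $U$ or to $U^*$. Its transcript $\mathcal T$, which includes its coins, determines a partial isometry $S$ that agrees with $U$ on $(\ker S)^\perp$. We may assume that each query to $U$ is a unit vector in the current $\ker S$, and each query to $U^*$ is a unit vector in $\ker S^*$. Thus $\operatorname{rank}S=t$.

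Fix $|z|=1$. We compare two laws for $U$:

- Under $\mathbb P$, $U$ is Haar.
- Under $\mathbb P_z$, a unit vector $u$ is uniform, $Uu=\bar zu$, and $U$ is Haar on $u^\perp$.

Given $\mathcal T$, let $\gamma$ be a uniform unit vector in $\ker S^*$, and set
$$R=(I-zS)^{-1},\quad D=\det(I-zS),\quad x=R\gamma,\quad q=|D|^2|x|^2 .$$
The sum $x=\gamma+zSx$ is orthogonal, so $|\Pi_{\ker S}x|=|\gamma|=1$. Hence $|x|\ge1$, and $\Theta=\Pi_{\ker S}R$ is a unitary map from $\ker S^*$ to $\ker S$. (It is essentially the Livšic characteristic function of $S$.) Also
$$\mathbb E[xx^*\mid\mathcal T]=\frac{\mathcal P}{N-t},\qquad \mathcal P:=R(I-SS^*)R^*=R+R^*-I. \tag{1}$$

Suppose the next query is $v$, with answer $w=Uv$. Put $y=z\Theta w$. The updated quantities are
$$S'=S+wv^*,\qquad D'=D\,(1-v^*y),\qquad R'=R+\frac{zRwv^*R}{1-v^*y}. \tag{2}$$
Queries to $U^*$ are symmetric under $(U,S,z)\mapsto(U^*,S^*,\bar z)$.

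Under $\mathbb P$, the vector $y$ is uniform on the unit sphere of $\ker S$. So $D\neq0$ almost surely. Averaging (2) over the phase of $w$ shows that
$$\log|D|^2\ \text{ and }\ \operatorname{tr}\mathcal P\ \text{ are martingales under }\mathbb P. \tag{3}$$
Moreover, whatever the algorithm does, $D$ is a product of independent factors $1-\alpha_k$, where $\alpha_k$ is a coordinate of a uniform unit vector in $\mathbb C^k$. This is an adaptive form of the decomposition in [2]. Expand $(1-\alpha_k)^s$, use $\mathbb E|\alpha_k|^{2j}=\binom{k-1+j}{j}^{-1}$, and apply Gauss's hypergeometric sum. For real $|s|\le N/8$ this gives
$$\mathbb E|D|^{2s}=\prod_{k=N-t+1}^N\frac{\Gamma(k)\Gamma(k+2s)}{\Gamma(k+s)^2}\le e^{Cs^2t/N}. \tag{4}$$

**Lemma 5 (planting identity).** For every nonnegative measurable $\chi$,
$$\mathbb E_z\,\chi(\mathcal T,uu^*)=\mathbb E\big[\,q^{-1}\chi(\mathcal T,\,xx^*/|x|^2)\big].$$

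*Proof.* The vector $x$ is uniform on the unit sphere of
$$\mathcal N=\{x:S^*x=zS^*Sx\}$$
for the norm $|\Pi_{\ker S}x|=|\Pi_{\ker S^*}x|$. This normed space and $|D|$ are unchanged by $(S,z)\mapsto(S^*,\bar z)$. The case $t=0$ is trivial, so it suffices to check the induction step for a query $v$ to $U$.

Let $k=N-t$, and let $a=\Pi_{\ker S}x=\Theta\gamma$, a uniform unit vector in $\ker S\cong\mathbb C^k$. Condition on $\mathcal T$ and on $u$ being parallel to $x$. Then $Ua=\bar zx-Sx=\bar z\gamma$. So $z\Theta U|_{\ker S}$ is Haar among the unitaries fixing $a$, and $y$ is uniform conditioned on $a^*y=a^*v$.

Put $\beta=1-|a^*v|^2$. The density of $\alpha_k$ at $\zeta$ is $\frac{k-1}\pi(1-|\zeta|^2)^{k-2}$. Hence, apart from the inductive weight $1/q$, the joint law of $(a,y)$ is
$$\frac{\pi\,\delta(a^*(y-v))}{(k-1)\beta^{k-2}}\,da\,dy=\frac{d_ya\;dy}{|y-v|^2\,\beta^{k-2}}.$$
Here $da$ and $dy$ are uniform probability measures, $d_ya$ is uniform on the unit sphere of $(y-v)^\perp$, and the equality is the coarea formula.

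The new space $\mathcal N'$ is cut out by $w^*x=zv^*x$, that is, by $a\perp y-v$. Its norm is $|Ma|$, where $M:(y-v)^\perp\to v^\perp$ is the orthogonal projection. We have $|Ma|^2=\beta$ and $|\det M|^2=|1-v^*y|^2/|y-v|^2$. A line that is uniform for the new norm has law
$$d'_ya=|\det M|^2\beta^{-(k-1)}d_ya.$$
The joint law is therefore $\beta\,|1-v^*y|^{-2}\,d'_ya\,dy$. Since $x'=x/\sqrt\beta$, (2) shows that this extra factor is exactly $q/q'$. ∎

**Lemma 6.** For $2\le p\le cN/t$, the norms in $L^p(\mathbb P)$ satisfy
$$\|1/q\|_p\le2,\qquad \||x|^2-1\|_p\le Cpt/N,\qquad \|q-1\|_p\le C\sqrt{pt/N}.$$

*Proof.* By (4), $\||D|^{\pm2}\|_p\le2$, which gives the first claim. Taking $s=\pm\sqrt{pN/t}$ in (4) gives $\|\log|D|^2\|_p\le C\sqrt{pt/N}$. After decreasing $c$, Hölder's inequality gives $\||D|^2-1\|_p\le C\sqrt{pt/N}$.

Next, $|x|^2-1$ is a nonnegative quadratic form in $\gamma$. By (1), its trace is
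$$\operatorname{tr}\mathcal P-(N-t)=t-2\operatorname{Re}(z\,\partial_zD/D).$$
The map $z\mapsto D$ is an $L^p$-valued polynomial of degree at most $t$. Bernstein's inequality, which holds for such polynomials by duality, gives $\|\partial_zD\|_p\le2t$. So the trace has $L^p$ norm $O(t)$. Each squared coordinate of $\gamma$ has $L^p$ norm $O(p/N)$. This proves the second claim, and the third follows by Hölder's inequality. ∎

## 4. The polynomial method

**Theorem 7.** Let $J\ge1$ be an integer, $M\ge CJm$, and $B$ any Hermitian matrix. Run an $m$-query algorithm with output in $[-1,1]$ on $\langle X_M\oplus\lambda\oplus B\rangle$. As a function of $\lambda\in[-1,1]$, its expected output is within $2^{-J}$ of a polynomial of degree at most $2Jm$.

*Proof.* Remove $B$ by (R2). Take $N=M+1$ and $\lambda=\operatorname{Re}z$. Under $\mathbb P_z$, the matrix $(U+U^*)/2$ has the law of $\langle X_M\oplus\lambda\rangle$, and $t=2m$ unitary queries suffice. If the output is $\chi(\mathcal T)$, Lemma 5 shows that its mean is
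$$\mathbb E[\chi/q]=\sum_{j<J}\mathbb E[\chi(1-q)^j]+\mathbb E[\chi(1-q)^J/q].$$
By Lemma 6, the last term is at most $2(C\sqrt{Jt/N})^J\le2^{-J}$ in absolute value.

The law of $(\mathcal T,\gamma)$ under $\mathbb P$ does not depend on $z$. Since $S$ has rank $t$, the function $q=|\operatorname{adj}(I-zS)\gamma|^2$ is a trigonometric polynomial in $z$ of degree at most $t$. So the sum has degree at most $Jt$. Averaging it over $z$ and $\bar z$ gives a polynomial in $\lambda$. ∎

**Corollary 8.** In the same setting, let $\mu,\nu$ be probability measures that either

(a) are supported in $[-1,1]$ and have equal moments up to degree $2Jm$, or

(b) are supported in $[-1/m,1/m]$ and have equal moments up to degree $8J$.

Then the expected outputs on $\langle X_M\oplus\Lambda_k(\mu)\rangle$ and $\langle X_M\oplus\Lambda_k(\nu)\rangle$ differ by at most $4k2^{-J}$.

*Proof.* Change one diagonal entry at a time, putting the others in $B$. This proves (a). For (b), the polynomial of Theorem 7 is bounded by $2e^{4J}$ on the disc of radius $2/m$, by (G). On $[-1/m,1/m]$ it is therefore within $2e^{4J}2^{-8J}\le2^{-J}$ of its Taylor polynomial of degree $8J$. ∎

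## 5. Why degree and sample size multiply

In this section $m\le n/\log^Cn$ for a large $C$, $N=\lfloor n/8\rfloor$, and $k=\lceil4\log_2n\rceil$.

A *cell of width* $\rho\in[1/n,\pi]$ is the image $\mathcal I=[a-r,a+r]$ under cosine of an interval of length $\rho$ in $[0,\pi]$. Note that $r\ge cn^{-2}$.

An *$h$-shallow* algorithm on a matrix $Y$ first draws a complex Gaussian matrix $G$ with $2m$ columns and receives $Y^jG$ for $j\le k$. It then makes $h$ adaptive queries.

We show that, inside a cell, $m$ arbitrary queries can be made no more useful than an $\tilde O(1+m\rho)$-shallow algorithm. We then bound what shallow algorithms learn.

### 5.1 Algorithms find few approximate eigenvectors

Fix a cell. Let $\omega$ be the probability density on $[0,\pi]$ proportional to $1/(r+|\cos\theta-a|)$. For $0<b\le2$, the set $\{\theta:|\cos\theta-a|\le b\}$ has measure comparable to $b/\sqrt{1-|a|+b}$. For $b\ge r$ this is $O(\rho b/r)$. Summing over dyadic $b$ gives
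$$1/\omega(\theta)\le C\rho\log n\,(1+|\cos\theta-a|/r). \tag{5}$$
Let $Z_j$ be diagonal with $j$ independent entries $\cos\theta$, where $\theta\sim\omega$.

**Lemma 9.** Let $A=\langle X_N\oplus Z_N\oplus B\rangle$, where $\|B\|\le1$ and $\dim B\le n$. Let $V$ hold the $m$ orthonormal queries of an algorithm. For $\alpha\ge1$, let $h_0$ count the singular values of $(A-a)V$ below $\alpha r$. Then
$$\mathbb Eh_0\le C(1+\alpha m\rho\log n).$$
Also, $\sigma_{\min}((A-a)V)\ge n^{-5}$ with probability $1-o(1)$.

*Proof.* Let $\Pi_X$ project onto the space of the mask, and put $\Gamma=V^*\Pi_XV$. Let $(\lambda_j,u_j)$ be the eigenpairs of the other blocks.

Fix $j$, and simulate the algorithm by (R2) with unitary queries to the block $X_N\oplus\lambda_j$. The component of every query in this block lies in $(\ker S)^\perp$. Therefore
$$\sup_{v\in\operatorname{range}V}\frac{|u_j^*v|^2}{|\Pi_Xv|^2}\le|\Pi_{\ker S}u_j|^{-2}-1.$$
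By Lemma 5 and (4), the right side has mean $\mathbb E|D|^{-2}-1=O(m/n)$. So $\Gamma$ is almost surely invertible, and the left side equals $u_j^*V\Gamma^{-1}V^*u_j$. Since $I=\Gamma+\sum_jV^*u_ju_j^*V$,
$$\mathbb E\operatorname{tr}\Gamma^{-1}\le Cm. \tag{6}$$
A randomly chosen eigenvalue of a Haar unitary is uniform on the circle. So, with probability $1-o(1)$, the mask has no eigenvalue within $n^{-4}$ of $a$, and $\Gamma\succeq n^{-2}I$ by (6). This proves the last claim.

Let $\Pi$ project onto the $h_0$-dimensional subspace of $\operatorname{range}V$ corresponding to the small singular values. It is determined by the transcript. Cauchy–Schwarz gives $h_0^2\le\operatorname{tr}(\Pi\Pi_X)\operatorname{tr}\Gamma^{-1}$, and hence
$$(\mathbb Eh_0)^2\le Cm\,\mathbb E\operatorname{tr}(\Pi\Pi_X). \tag{7}$$

Now simulate with unitary queries to the block $X_N$ itself. The law $\mathbb P$ gives $A$. The law $\mathbb P_z$, with $z=e^{\pm i\theta}$ and $\theta\sim\omega$, gives $A'=\langle X_{N-1}\oplus Z_{N+1}\oplus B\rangle$. Write $\mathbb E'$ for expectation on input $A'$.

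By Lemma 6 with $p=C\log n$, we have $1/2\le q\le q|x|^2\le2$ outside an event of probability $n^{-10}$. Lemma 5 then gives
$$\mathbb E[x^*\Pi x]\le2\,\mathbb E_z[u^*\Pi u]+n^{-4},\qquad \mathbb E'h_0\le2\,\mathbb Eh_0+1.$$
Since $\mathbb E\int|D|^{-2}d\theta<\infty$, the spectral radius of $S$ is almost surely less than 1. So $\mathcal P$ averages to the identity over the circle. Using (1), then exchangeability of the entries of $Z_{N+1}$ and (5), we obtain
$$\begin{aligned}\mathbb E\operatorname{tr}(\Pi\Pi_X)&\le CN\int_0^\pi\mathbb E_z[u^*\Pi u]\,d\theta+n^{-3}\\&\le C\rho\log n\;\mathbb E'\operatorname{tr}\big[\Pi(I+|A'-a|/r)\big]+n^{-3}\\&\le C\alpha\rho\log n\,(\mathbb Eh_0+1).\end{aligned}$$
Substituting into (7) finishes the proof. ∎

### 5.2 Reduction to shallow algorithms

**Proposition 10.** Let $P$ be a polynomial of degree at most $n$, with $|P|\le2$ on $[-1,1]$. Suppose $m$ queries estimate $\operatorname{tr}P$ within $\eta$, with probability $0.99$, on Hermitian contractions of dimension $4N$. Fix a cell $\mathcal I$ of width $\rho$, and put $h=C(1+m\rho)\log^5n$. Then an $h$-shallow algorithm estimates $\operatorname{tr}P(Y)$ within $\eta+n^{-5}$, with probability $0.9$, for every $N\times N$ Hermitian $Y$ with spectrum in $\mathcal I$.

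*Proof.* Sample the first two blocks of
$$A=X_N\oplus Z_N\oplus aI_N\oplus Y.$$
It suffices to estimate $\operatorname{tr}P(A)$.

*Step 1: a normal form.* Run the given algorithm on $(\langle A\rangle+\tau\Xi)/(1+n\tau)$, where $\tau=n^{-10}$ and $\Xi$ is GUE with unit-variance entries. With probability $1-o(1)$ we have $\|\Xi\|\le n$. This matrix is then a contraction, and its trace of $P$ is within $n^{-5}$ of $\operatorname{tr}P(A)$, because $|P'|\le2n^2$ by Markov's polynomial inequality.

The components of an answer along earlier queries are known by symmetry. The remaining components carry fresh Gaussian noise. We can therefore produce the answers from products with $\langle A\rangle$ corrupted by independent complex Gaussian noise of scale $\tau$. Along the current query, we take the real part and add further noise.

Sample the rotation in $\langle A\rangle$ lazily. Send the new direction of query $t$ to the normalized component of a fresh Gaussian $g_t$ orthogonal to the directions already used. Treat new answer directions in the same way, using private coins. The result is a procedure that issues orthonormal vectors $v_t$ and receives $y_t$, where
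$$y_t=Av_t+\tau\zeta_t,\qquad v_t\in\operatorname{span}(g_t,\,v_{<t},\,y_{<t}), \tag{8}$$
and the $g_t,\zeta_t$ are independent standard complex Gaussian vectors.

*Step 2: the simulator.* A hat denotes the component in the block $Y$. Use the $2m$ vectors $\hat g_t,\hat\zeta_t$ as $G$. Put $\delta=n^{-12}$. Maintain a subspace $F$, initially zero, on which $Y$ is known. At step $t$:

1. Add $Y^j\hat g_t$ and (if $t>1$) $Y^j\hat\zeta_{t-1}$ to $F$, for all $j<k$.
2. While $\|\Pi_{F^\perp}[\hat v_1,\dots,\hat v_t]\|>\delta$, query the top left singular vector of this matrix and add it to $F$. This rule is borrowed from online PCA [10]. Call the resulting space $F_t$.
3. Answer $y_t=Av_t+e_t+\tau\zeta_t$, where $e_t=-(Y-a)\Pi_{F_t^\perp}\hat v_t$. This needs no further query.

Given $A$, the $g$'s and the coins, $e_t$ is determined by the earlier answers, and $|e_t|\le\delta$. By the chain rule, the relative entropy between this process and (8) is at most $m\delta^2/\tau^2=o(1)$. So the accuracy guarantee and the probabilistic conclusions of Lemma 9 carry over, up to probability $o(1)$. It remains to count the queries.

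*Step 3: the errors.* Let $E=[e_1,\dots,e_m]$ and $\ell=1+\lceil\log_2m\rceil$. We claim that $\|E\|\le r\delta\ell$.

It suffices to show $\|[\Pi_{F_t^\perp}\hat v_t]_t\|\le\delta\ell$. Let $s=\lceil m/2\rceil$, and subtract $\Pi_{F_s^\perp}[\hat v_1,\dots,\hat v_s]$, of norm at most $\delta$, from the first $s$ columns. What remains consists of two matrices of the same type, built from $(\Pi_{F_s}\hat v_t)_{t\le s}$ and $(\hat v_t)_{t>s}$. They have disjoint columns and orthogonal ranges. The claim follows by induction.

*Step 4: the queries are shallow up to low rank.* Put $B=(A-a)V+E$. Induction in (8) gives
$$V=V_0+BT,$$
where $T$ is strictly upper triangular and column $t$ of $V_0$ lies in $\operatorname{span}(g_{\le t},\zeta_{<t})$.

On the block $aI_N$, the matrix $B$ vanishes, so $V_0$ agrees with $V$ there. With probability $1-o(1)$, the norm of the Gaussian matrix $[g_t,\zeta_t]_t$ is at most three times the least singular value of its rows in this block. Hence $\|V_0\|\le3$ and $\|BT\|\le4$.

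Apply Lemma 9 with $\alpha=65\ell$. With probability $0.98$, all singular values of $B$ are at least $n^{-5}/2$, and all but $h_0\le C(1+m\rho\log^2n)$ of them are at least $64\ell r$. Since $T=B^+(BT)$,
$$\|T\|\le8n^5,\qquad T=T'+T'',\qquad r\|T'\|\le\frac1{16\ell},\qquad \operatorname{rank}T''\le h_0.$$
Iterate the identity $\hat V=\hat V_0+ET+(Y-a)\hat VT$ to get
$$\hat V=\sum_{j<k}(Y-a)^j\hat V_0T^j+W,\qquad W=\sum_{j<k}(Y-a)^jET^{j+1}+(Y-a)^k\hat VT^k.$$
Column $t$ of the first sum lies in $F$ from step $t$ on.

The common kernel of the matrices $T''(T')^j$, $j<k$, has codimension at most $kh_0$. On it, $T^j=(T')^j$ for $j\le k$, so $W$ has norm at most $\delta/15+16^{-k}\le\delta/4$ there. Thus $W=W_1+W_2$, with
$$\operatorname{rank}W_1\le kh_0,\qquad \|W_1\|\le n^{O(k)},\qquad \|W_2\|\le\delta/4.$$

*Step 5: counting.* Put $M=\Pi_{F^\perp}W_1$. The potential $\log\det(I+\delta^{-2}M^*M)$ is nonnegative, never increases, and starts at $O(k^2h_0\log n)$.

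When the simulator queries a unit vector $\phi$, we have $\Pi_{F^\perp}Wb=\sigma\phi$ for some unit $b$ and some $\sigma>\delta$. So $|\phi^*Mb|\ge3\sigma/4$ and $|Mb|\le5\sigma/4$. The determinant is multiplied by
$$1-\phi^*M(\delta^2I+M^*M)^{-1}M^*\phi\le1-\frac{|\phi^*Mb|^2}{\delta^2+|Mb|^2}\le\frac{32}{41}.$$
There are therefore at most $O(k^2h_0\log n)\le h$ queries on the events above. The simulator aborts if it would exceed $h$. ∎

### 5.3 What shallow algorithms learn

**Proposition 11.** There is $K=O(\log^5n)$ with the following property. Let $N/2\le M\le N$. Consider the input $\langle X_M\oplus\lambda\oplus B\rangle$, with $\lambda$ drawn from one of two laws $\mu,\nu$ on $[-1,1]$. The total variation distance between the two transcripts is

(a) $O(\sqrt{m/n})$ for any $m$-query algorithm;

(b) $O(\sqrt{h/n})$ for any $h$-shallow algorithm with $\log^4n\le h\le cn$, provided $\mu,\nu$ have equal moments up to degree $K$.

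*Proof.* Remove $B$ by (R2), which preserves shallowness because $G$ is rotation invariant. Work with a unitary $U$ of dimension $N'=M+1$. We prove (b) first.

The first phase is simulated by computing $U^jG$ for $|j|\le k$, using $t_0=4mk$ queries. Let $\mathcal T_0$ and $S$ describe this phase, and let $\mathcal T_1$ be the final transcript, of length $t_1=t_0+2h$. By Lemma 5, the likelihood ratio of $\mathbb P_z$ to $\mathbb P$ on $\mathcal T_i$ is
$$\mathcal L_i(z)=|D_i|^{-2}\,\mathbb E[\,|x_i|^{-2}\mid\mathcal T_i].$$

*The powers of $S$ decay.* Put $G_j=U^jG/\sqrt{N'}$. Call $\mathcal T_0$ *good* if the Gram matrix of $[G_{-k},\dots,G_k]$ is within $1/(20k)$ of $I$. Standard Gaussian concentration gives
$$\|G^*U^jG-\operatorname{tr}(U^j)I\|\le C\sqrt{n(m+\log n)}$$
with probability $1-n^{-2}$. Also $\mathbb E|\operatorname{tr}U^j|^2\le|j|$ for $j\neq0$ [7]. So the bad event has probability $O(k^2/n)$ under $\mathbb P$. By Lemma 6 and Cauchy–Schwarz, it has probability $O(k/\sqrt n)$ under each $\mathbb P_z$.

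On the good event, $SG_j=G_{j+1}$ for $j<k$, and $\|SG_k\|\le1/(10k)$. For a unit vector $v$, write $Sv=\sum_{j>-k}G_jb_j$, where $\sum|b_j|^2\le2$. Each term passes through $G_k$ within $2k$ further applications of $S$. Hence $\|S^{2k+1}\|\le1/2$, and so $\|R\|\le6k$.

*The first phase has low degree.* On the good event, consider the series
$$\xi:=\log|D_0|^2=-2\operatorname{Re}\sum_{j\ge1}z^j\operatorname{tr}(S^j)/j,\qquad x_0=\sum_{j\ge0}z^jS^j\gamma.$$
Both can be truncated at degree $O(k\log n)$ with error $n^{-3}$. Since $|x_0|^2\in[1,36k^2]$, a geometric series with $O(k^2\log n)$ terms approximates its reciprocal within $n^{-2}$. The Taylor polynomial of $e^{-\xi}$ of degree $J=C\log n$ has error at most $2^{-J}e^{3|\xi|}$.

Thus $\mathcal L_0(z)$ is within $Cn^{-2}e^{3|\xi|}$ of a trigonometric polynomial of degree $K=O(\log^5n)$, whose coefficients depend only on $\mathcal T_0$. By (4), $\mathbb Ee^{3|\xi|}=O(1)$. Lift $\mu,\nu$ symmetrically to the circle, where their trigonometric moments agree up to degree $K$. We get
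$$\mathbb E\Big[\mathbf 1_{\rm good}\Big|\int\mathcal L_0\,d(\mu-\nu)\Big|\Big]=O(n^{-2}). \tag{9}$$

*The second phase adds little.* Put $s_i=\mathbb E[|x_i|^2\mid\mathcal T_i]=\operatorname{tr}\mathcal P_i/(N'-t_i)$. Any random variable $y\ge1$ satisfies
$$1\le\mathbb Ey\cdot\mathbb E(1/y)\le1+\operatorname{Var}y.$$
On the good event, $\operatorname{Var}(|x_0|^2\mid\mathcal T_0)\le C\|R\|^4/n$. Therefore
$$\log\frac{\mathcal L_0}{\mathcal L_1}\le\log\frac{|D_1|^2}{|D_0|^2}+\log\frac{s_1}{s_0}+\frac{Ck^4}n.$$
By (3) and Jensen's inequality,
$$\mathbb E\Big[\log\frac{\mathcal L_0}{\mathcal L_1}\,\Big|\,\mathcal T_0\Big]\le\log\frac{N'-t_0}{N'-t_1}+\frac{Ck^4}n\le\frac{Ch}n.$$
The left side is a conditional relative entropy. Pinsker's inequality gives
$$\mathbb E[\mathbf 1_{\rm good}|\mathcal L_1-\mathcal L_0|]\le C\sqrt{h/n}$$
for each $z$. Together with (9) and the bound on the bad event, this proves (b).

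For (a), use the second-phase argument with an empty first phase, so that $\mathcal L_0=1$ and the variance term vanishes. ∎

## 6. Proof of Theorem 1

### Upper bound

Let $d_0=0$ and $d_{j+1}=\min\{2d_j+1,m\}$, stopping at $d_s=m$. Let $P_j$ be the best approximation to $f$ of degree $d_j$. Estimate $\operatorname{tr}(P_{j+1}-P_j)(A)$ by (H), with $\lceil sm/d_{j+1}\rceil$ fresh vectors.

The total cost is $O(m\log^2n)$. The bias is at most $nE_m(f)$. Since $|P_{j+1}-P_j|\le2E_{d_j}(f)$, the total variance is at most $16(n/m)\max_{d<m}(d+1)E_d(f)^2$. Chebyshev's inequality finishes the proof.

### Localization

Write $E_K(P;\mathcal I)$ for the best approximation error on $\mathcal I$, with $K$ as in Proposition 11.

**Lemma 12.** Let $P$ have degree at most $m_1\le n$, with $|P|\le2$ on $[-1,1]$. Suppose $H:=\max_d\sqrt{d+1}\,E_d(P)\ge1/2$. Then either $E_0(P)\ge H/\log^Cn$, or some cell $\mathcal I$ of width $\rho\ge1/m_1$ has
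$$E_K(P;\mathcal I)\ge H\sqrt\rho/\log^Cn.$$

*Proof.* Let $d<m_1$ attain the maximum, and let $C_0$ be a large constant. If $d\le C_0K\log n$, the first alternative holds. Otherwise put $\rho=C_0K\log n/d$ and $s=\lfloor d/3\rfloor$. With $T_j$ the Chebyshev polynomials, define
$$W(\phi)=\frac{T_{2s}(\cos(\phi/2)/\cos(\rho/4))}{T_{2s}(1/\cos(\rho/4))}.$$
This trigonometric polynomial has degree $s$. It satisfies $|W|\le W(0)=1$, and $|W|\le2e^{-s\rho/2}$ for $\rho/2\le|\phi|\le\pi$.

Multiply $W$ by the Dirichlet kernel of degree $s+K$. The resulting even kernel $\mathcal K$ has degree at most $d$ and $L^1$ norm $O(\log n)$. It reproduces all trigonometric polynomials of degree at most $K$.

For $g=P\circ\cos$, some $\theta_0$ has $|g-\mathcal K*g|(\theta_0)\ge E_d(P)$. Choose a cell $\mathcal I$ of width $\rho$ containing $\cos\theta$ for all $|\theta-\theta_0|\le\rho/2$. The best degree-$K$ approximation to $P$ on $\mathcal I$ is bounded by $n^{CK}$ on $[-1,1]$, by (G). Subtracting it does not change $g-\mathcal K*g$. Hence
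$$E_d(P)\le C\log n\;E_K(P;\mathcal I)+n^{CK}e^{-s\rho/2}.$$
For large $C_0$, the last term is at most $n^{-2}\le E_d(P)/2$. Finally, $E_d(P)=H/\sqrt{d+1}\ge cH\sqrt{\rho/(K\log n)}$. ∎

### Lower bound

Suppose $m\le n/L$ queries achieve error $\eta$. None of the logarithmic losses below depends on $L$. Constant $f$ is trivial, so shift and scale to make $\max|f|=E_0(f)=1$. Then $1\le\Phi(f,n,Lm)\le2n$. Put $\eta'=\eta+n^{-5}$.

*The first term.* Apply (R3) and clip the output to $[-n,n]$. This gives an estimator with $O(m\log n)$ queries and bias at most $\eta'$. Apply Corollary 8(a) with $J=C\log n$, with $\lfloor n/4\rfloor$ diagonal entries, and with the measures from (D). We obtain
$$nE_{m_1}(f)\le C\eta',\qquad m_1=\lceil Cm\log^2n\rceil. \tag{10}$$
If $E_{m_1}(f)\ge1/2$, we are done. Otherwise, let $P$ be the best approximation to $f$ of degree $m_1$. It satisfies the hypotheses of Lemma 12. By (10), $O(m)$ queries estimate $\operatorname{tr}P$ within $C\eta'$, with probability $0.99$.

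*The second term.* Suppose first that Lemma 12 gives a cell $\mathcal I=[a-r,a+r]$. Since $\rho\ge1/m_1$, Proposition 10 supplies an $h$-shallow algorithm with $h=Cm\rho\log^7n$ and error $C\eta'$.

Take $\mu,\nu$ from (D) for the function $P(a+rx)$ and degree $K$. Put $\Delta=\lfloor c\sqrt{n/h}\rfloor$, and define
$$Y_\mu=a+r\langle X_{N-\Delta}\oplus\Lambda_\Delta(\mu)\rangle,$$
and $Y_\nu$ likewise. Applying Proposition 11(b) once for each diagonal entry shows that the two transcripts are within $0.1$ in total variation. The two means of $\operatorname{tr}P(Y)$ differ by $2\Delta E_K(P;\mathcal I)$.

We next bound the variances. By Bernstein's inverse approximation theorem, $P\circ\cos$ is $\frac12$-Hölder with constant $CH$. The map $\phi\mapsto\arccos(a+r\cos\phi)$ is $\rho$-Lipschitz. Indeed, with $a_\pm=a\pm r$ and $x=a+r\cos\phi$, its squared derivative is
$$\frac{(a_+-x)(x-a_-)}{(1-x)(1+x)}\le\frac{(a_+-a_-)^2}{(1-a_-)(1+a_+)}\le\rho^2.$$
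So $g(\phi)=P(a+r\cos\phi)$ is $\frac12$-Hölder with constant $CH\sqrt\rho$.

By [7], the mask contributes variance at most $\sum_j|j||\hat g(j)|^2$. Each dyadic range of $j$ contributes $O(H^2\rho)$, and $g$ has degree at most $n$. Adding the diagonal entries gives
$$\operatorname{Var}\operatorname{tr}P(Y)\le CH^2\rho\,(\log n+\Delta).$$
Now $\Delta\ge\sqrt L/\log^Cn$. For our large $L$, the gap between the means therefore exceeds 20 standard deviations. An estimate accurate to a quarter of the gap would distinguish the two inputs. Hence
$$\eta'\ge c\Delta E_K(P;\mathcal I)\ge\sqrt{n/m}\;H/\log^Cn. \tag{11}$$

In the other case of Lemma 12, run the same argument on the original algorithm. Take $\mathcal I=[-1,1]$, point masses at a maximizer and a minimizer of $P$, and $\Delta=\lfloor c\sqrt{n/m}\rfloor$, and use Proposition 11(a). This again gives $\eta'\ge\sqrt{n/m}\,H/\log^Cn$.

Finally, $E_d(f)\le E_d(P)+E_{m_1}(f)$ for all $d$. By (10) and (11),
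$$\Phi(f,n,Lm)\le(n+\sqrt n)E_{m_1}(f)+\sqrt{n/(Lm)}\,H\le C\eta'.$$
Since $\Phi\ge1$, the term $n^{-5}$ in $\eta'$ can be absorbed. ∎

### Proof of Corollary 2

After an affine change of variable and subtraction of a constant, the logarithm on $[1,\kappa]$ becomes
$$f=-2\sum_{j\ge1}\varrho^jT_j/j,\qquad \varrho=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}.$$
Truncation gives $E_d(f)\le Ce^{-d/\sqrt\kappa}\log\kappa$.

The de la Vallée Poussin mean of degree $2d+1$ has error at most $4E_d(f)$. Evaluating that error at $x=1$ gives $4E_d(f)\ge2\sum_{j\ge2d+2}\varrho^j/j$. This is at least a constant for $d\le\sqrt\kappa$. Substitute both bounds into Theorem 1. ∎

## 7. Proof of Theorem 3

Both remaining upper bounds use the deflation procedure of [1, §3.1], followed by the power method.

**Fact 13 [1].** For any constant $\beta$ and any $m\le n$, $O(m\log n)$ queries find the following with probability $0.99$: an orthogonal splitting of $\mathbb R^n$, an explicit symmetric matrix $A_1$ on the first summand, and a number $\tau$. If $B$ is the compression of $A$ to the second summand, then
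$$\|A-A_1\oplus B\|\le n^{-\beta}\|A\|,\qquad \|B\|\le\tau\le C\sigma_m(A)+n^{-\beta}\|A\|.$$

In this section, constants may depend on $p$. Write $F=\sum_i\sigma_i^p$.

**Upper bound.** Let $m$ be a power of two comparable to $C((n/\varepsilon)^{1/(p+1)}+1/\varepsilon)$. We may assume $m\le n$, and thus $\varepsilon\ge1/n$. After Fact 13, it remains to estimate $\operatorname{tr}|B|^p\le F$, and we have $\tau^p\le CF/m$.

Fix an even integer $b>p$, and put
$$g_d(x)=c_p\int_0^d\sin^b(tx)\,t^{-p-1}dt,$$
normalized so that $g_\infty(x)=|x|^p$. Split $g_m$ into the pieces $g_1$ and $g_d-g_{d/2}$, for $d=2,4,\dots,m$. The piece at level $d$ lies between $0$ and $\min\{|x|^p,Cd^{-p}\}$ on $[-1,1]$. It is even, entire, and bounded by $e^{Cd}$ on $|z|\le2$. So an even polynomial of degree $O(d+\log n)$ approximates it on $[-1,1]$ within $n^{-C}$.

Estimate the trace of each piece at $B/\tau$ by (H), with $\lceil m\log n/d\rceil$ vectors, and multiply by $\tau^p$. The total cost is $\tilde O(m)$. The bias is at most $Cn(\tau/m)^p\le CFn/m^{p+1}$. The variance is at most
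$$\sum_d\frac{Cd}{m\log n}\,(\tau/d)^pF\le CF^2\max\{m^{-2},m^{-1-p}\}.$$
Our choice of $m$ makes the bias and the standard deviation at most $\varepsilon F/10$.

**Lower bound.** We first show that for each $K\ge2$ there are $\delta\ge K^{-C}$ and probability measures $\mu,\nu$ on $[-1,1]$, with equal moments up to degree $K$, such that
$$\int|x|^p\,d\mu\ge3\int|x|^p\,d\nu+\delta. \tag{12}$$
By (D), it suffices to rule out a polynomial $P$ of degree at most $K$ with $|x|^p-\delta\le P\le3|x|^p+\delta$. We may take $P$ even.

Let $j$ be the largest even integer below $p$, so $j<p<j+2$. Let $P_0$ be the degree-$j$ Taylor polynomial of $P$. By (G), $|P|\le4e$ on $|z|\le1/K$. So, for $|x|\le x_0:=K^{-C}$,
$$|P(x)-P_0(x)|\le C(K|x|)^{j+2}\le|x|^p/4.$$
Take $\delta=(\beta x_0)^p$ for a small constant $\beta$. Then $P_0(x_0)\ge x_0^p/2$. On the other hand, $|P_0|\le5\delta$ on $[-\beta x_0,\beta x_0]$, so (G) gives $|P_0(x_0)|\le C\beta^{p-j}x_0^p$. This contradiction proves (12).

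Now amplify an $m$-query algorithm by (R3) to $m_0=O(m\log n)$ queries, and clip its output to $[0,n]$. Take $J=\lceil C\log n\rceil$, $M=\lceil CJm_0\rceil$ and $K=8J$. If $M>n/4$, then already $m=\tilde\Omega(n)$.

Otherwise, scale $\mu,\nu$ by $1/m_0$ and apply Corollary 8(b) with $k=\lfloor n/4\rfloor$. The mask has $\operatorname{tr}|X_M|^p\le M$, with the same mean under both inputs. By (12) and the relative error guarantee, the expected outputs differ by at least
$$\tfrac12k\delta m_0^{-p}-2\varepsilon M-n^{-C}.$$
By Corollary 8, they differ by at most $n^{-C}$. Hence $m^{p+1}=\tilde\Omega(n/\varepsilon)$.

For the term $1/\varepsilon$, apply Theorem 1 to $f=|x|^p$ in dimension $n_0=\min\{n,\lfloor c/\varepsilon\rfloor\}$. The algorithm has additive error at most $c$ there, whereas $\Phi\ge1/2$. So $m=\tilde\Omega(n_0)$.

**Positive semidefinite inputs.** Running an algorithm on $A^2$ gives the lower bound with $2p$ in place of $p$. For the upper bound, use the estimator above with exponent $2p$ on $(B/\tau)^{1/2}$. Its polynomials are even, so they are polynomials in $B$. ∎

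## 8. Proof of Theorem 4

**(a)** Apply Fact 13, and let $\nu$ be the counting measure of the eigenvalues of $B/\tau$. Put
$$\psi(x)=\min\{|x|,1/m\},\qquad S=\int\psi\,d\nu,\qquad \tilde T_j=T_j-T_j(0).$$
For $j\le m$ we have $|\tilde T_j(x)|\le2\min\{j|x|,1\}$, so $\tilde T_j^2\le4m\psi$.

Let $\ell=\lceil\log_2n\rceil$. For each $i\le m\ell$, run a Krylov sequence of length $\min\{m,\lfloor m\ell/i\rfloor\}$ from a fresh Gaussian vector. This costs $O(m\log^2n)$ queries and gives $\lfloor m\ell/j\rfloor$ samples of $\int\tilde T_j\,d\nu$. By (H), their average $\hat t_j$ has variance at most $CjS/\ell$.

Among nonnegative measures on $[-1,1]$ with the same mass as $\nu$, let $\hat\nu$ minimize
$$\mathcal J(\nu')=\int\psi\,d\nu'+\Big(\sum_{j=1}^mj^{-2}\Big(\hat t_j-\int\tilde T_j\,d\nu'\Big)^2\Big)^{1/2}.$$
The weighted moment norm comes from [13]. By Markov's inequality, with probability $0.9$,
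$$\mathcal J(\hat\nu)\le\mathcal J(\nu)\le S+C\sqrt S.$$

Let $\varphi$ be 1-Lipschitz with $\varphi(0)=0$. Convolve $\varphi\circ\cos$ with the Jackson kernel and subtract the value at $x=0$. This gives a polynomial $P=\sum_{j\le m}c_j\tilde T_j$ such that $|\varphi-P|\le C/m$ and $P\circ\cos$ is 1-Lipschitz. The Lipschitz bound implies $\sum j^2c_j^2\le2$ and $|P(x)|\le\frac\pi2|x|$. Thus $|\varphi-P|\le C\psi$, and
$$\Big|\int\varphi\,d(\hat\nu-\nu)\Big|\le C(\mathcal J(\hat\nu)+\mathcal J(\nu))\le C(S+1).$$

Rescale $\hat\nu$ by $\tau$, add the eigenvalues of $A_1$, and divide the mass by $n$. The $W_1$ error is at most $C\tau(S+1)/n+n^{-\beta}\|A\|$. The claim follows because $\tau S\le\sum_i\min\{\sigma_i,\tau/m\}$ and $\sigma_m\le n\Psi(\sigma,m)$.

**(b)** Take $J=\lceil2\log_2n\rceil$, and let $M=O(Jm)$ be as in Theorem 7. Choose the constant in $m'$ so that $m'/M$ is a large constant. If $s_{m'}=0$ there is nothing to prove, so scale to $s_{m'}=1$.

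Put $a_i=\min\{s_i,1/m'\}$, and choose $j$ maximizing $ja_j$. Then $j\ge m'$ and
$$n\Psi(s,m')\le ja_j(1+\ln n).$$
Let $K=8J+1$ and $k=\lfloor j/4\rfloor$. For $i$ uniform modulo $K$, let $\mu$ and $\nu$ be the laws of
$$a_j\cos(2\pi i/K)\qquad\text{and}\qquad a_j\cos(\pi(2i+1)/K).$$
Their moments agree up to degree $K-1$. By Corollary 8(b), no $m$-query algorithm distinguishes $\langle X_M\oplus\Lambda_k(\mu)\rangle$ from $\langle X_M\oplus\Lambda_k(\nu)\rangle$ with constant advantage.

The real forms of both matrices, padded with zeros, satisfy $\sigma_i\le s_i$. Indeed, they have norm at most $1$, rank at most $j$, and at most $2M\le m'$ singular values above $a_j$.

Consider the 1-Lipschitz function
$$\varphi(x)=\min\{\operatorname{dist}(x,\operatorname{supp}\mu),\ a_j/K\}.$$
It vanishes on the support of $\mu$, and $\int\varphi\,d\nu\ge ca_j/K$. So the diagonal entries contribute $0$ to $\operatorname{tr}\varphi$ in the first case, and at least $cka_j/K$ with probability $0.99$ in the second. The mask contributes at most $Ma_j/K$, which is much smaller, and the padding contributes equally in both cases.

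An algorithm with $W_1$ error below a small multiple of $ka_j/(Kn)$ would therefore distinguish the two inputs. This quantity is $\Omega(\Psi(s,m')/\log^2n)$. ∎
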